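\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,stmaryrd}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\A{\mathbb A}
\def\W{\mathcal W}\def\tW{\widetilde{\mathcal W}}\def\E{\mathcal E}
\def\cS{\mathcal S}\def\cZ{\mathcal Z}\def\cC{\mathcal C}\def\O{\mathcal O}
\def\fM{\mathfrak M}\def\bX{\bar X}\def\tB{\widetilde B}
\def\Drig{D_{\mathrm{rig}}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\wt}{wt}

\begin{document}

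\title{An eigencurve for supercuspidal modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be odd and let $K/\Q_p$ be the unramified quadratic extension. Under the Taylor--Wiles hypothesis, we construct a rigid analytic curve interpolating the newforms whose component at $p$ is a wild supercuspidal representation attached to $K$. These forms, and all their twists, have infinite slope. The curve lies over the weight space of $K^\times$, with a compact set removed from its center. We prove that (a) its points over classical weights are classical, and every such newform occurs, (b) each irreducible component covers a connected component of weight space up to a discrete set, and so reaches the boundary, and (c) each irreducible component contains newforms of every wild type with the given central character.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
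\tableofcontents

\section{Introduction}

\subsection{Families of infinite slope}
The eigencurve of Coleman and Mazur \cite{CM} interpolates the eigenforms of finite slope. Much of its strength comes from a global property: each irreducible component covers almost all of a weight disk. One can therefore travel along a component from any given form to forms that are highly ramified at $p$. Liu, Wan and Xiao \cite{LWX} described what one finds there, near the boundary of weight space. Their work has since been extended in \cite{DY,RZ,Ye,LTXZ}.

This theory says nothing about a form that is supercuspidal at $p$. The operator $U_p$ kills such a form and all its twists, so there is no spectral curve. The purpose of this paper is to construct an eigencurve for these forms nevertheless, and to show that it has the same global property.

Let $p$ be odd. Let $K/\Q_p$ be the unramified quadratic extension, $c$ its conjugation and $\eta$ its quadratic character. Fix a finite extension $E$ of $K$, with ring of integers $\O$ and residue field $\F$, and a finite set of places $\Sigma\ni p,\infty$. Let
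\[
\bar\rho:G_{\Q,\Sigma}\to\GL_2(\F)
\]
be odd and absolutely irreducible on $G_{\Q(\zeta_p)}$. Let $\psi$ be a lift of $\det\bar\rho$ which is a finite order character times a power of the cyclotomic character. Let $R$ be the deformation ring of $\bar\rho$ with determinant $\psi$, and $\cZ$ its rigid generic fiber. We write $\rho_z$ for the representation at $z\in\cZ$.

A \emph{wild type} is a smooth character $\chi$ of $K^\times$ such that $\chi/\chi^c$ is nontrivial on $1+p\O_K$ and $\det\Ind\chi$ is the Weil--Deligne representation of $\psi$ at $p$. We say that $z$ \emph{has type $\chi$} if $\rho_z$ is de Rham at $p$, with distinct Hodge--Tate weights and Weil--Deligne representation $\Ind\chi$. By the Fontaine--Mazur conjecture, which is known here \cite{Ki09,Tu}, such a $\rho_z$ is a Tate twist of the representation of a newform. The component at $p$ of this newform is the supercuspidal representation attached to $\chi$, up to an unramified twist.

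\emph{Weight space} $\W$ is the space of continuous characters $\delta$ of $K^\times$ with $\delta|_{\Q_p^\times}=\psi\eta$. We also view them as characters of $G_K$, so that $\det\Ind\delta=\psi$. Fix $\theta\in\O_K^\times$ with $\theta^c=-\theta$, and put
\[
\xi=\delta/\delta^c,\qquad T=\delta(\exp(p\theta))-1,\qquad w=\log(1+T)/p\theta .
\]
Then $\W$ is a union of $p+1$ open disks with parameter $T$, and $\xi$ has Sen weights $\pm w$. Let $\W^\circ$ be the complement of the compact set where $1+T\in\exp(p\theta\Z_p)$. It contains the boundary annuli $|T|>1/p$.

The groups $H^1(K,\xi)$ form a vector bundle of rank two on $\W^\circ$. We shall see that it is canonically a sum of two line bundles (Proposition~\ref{P:split}). Let $\tW$ be the space of pairs $(\delta,\ell)$ with $\ell$ one of the two lines. It is a disjoint union of two copies of $\W^\circ$. We call $(\delta,\ell)$ a \emph{classical weight of type $\chi$} if
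\[
\delta(\alpha)=\chi(\alpha)\,\alpha^{k_1}(\alpha^c)^{k_2}
\]
for integers $k_1\ne k_2$, and $\ell$ is the Bloch--Kato line $H^1_f(K,\xi)$. In this case $w=k_1-k_2$.

Our main result is the following.

\begin{theorem}\label{T:main}
There is a reduced rigid analytic space $\E$, equidimensional of dimension one, with maps $\E\to\cZ$ and $\wt:\E\to\tW$, such that the following hold.
\begin{enumerate}
\item Every point of $\E$ over a classical weight of type $\chi$ maps to a point of type $\chi$, and so comes from a newform of weight $|w|+1$. Every point of $\cZ$ of type $\chi$ arises in this way. The map $\wt$ is \'etale at these points.
\item For every irreducible component $C$ of $\E$, the image $\wt(C)$ is the complement of a discrete set in a connected component of $\tW$.
\end{enumerate}
\end{theorem}

We call the points in (1) \emph{classical}. No condition of small slope is needed for classicality.

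\begin{corollary}\label{C:types}
Let $C$ be an irreducible component of $\E$ and $\chi$ any wild type. Then $C$ contains classical points of type $\chi$ of infinitely many weights, and they are Zariski dense in $C$.
\end{corollary}

Thus a newform of one wild type lies in an irreducible analytic family with newforms of every other wild type, of arbitrarily large conductor. Both statements are proved in Section~\ref{S:curve}. They rest on a local theorem, proved in Subsection~\ref{SS:local}. Let $\cS\to\tW$ be the total space of the line bundle $\ell$.

\begin{theorem}\label{T:local}
To each point $x=(\delta,y)$ of $\cS$ one can attach an absolutely irreducible two-dimensional representation $V_x$ of $G_{\Q_p}$, with determinant $\psi$, such that the following hold.
\begin{enumerate}
\item Locally on $\tW$, the $\Drig(V_x)$ are the fibers of a family of $(\varphi,\Gamma)$-modules on $\cS$.
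\item For fixed $(\delta,\ell)$ the $V_{\delta,y}$ are pairwise non-isomorphic, and $V_{\delta,0}=\Ind\delta$.
\item If $(\delta,\ell)$ is classical of type $\chi$, the $V_{\delta,y}$ are exactly the de Rham representations with weights $k_1,k_2$ and Weil--Deligne representation $\Ind\chi$, with one exception. The missing one is $\Ind\delta'$, where $\delta'$ is obtained from $\delta$ by exchanging $k_1$ and $k_2$.
\end{enumerate}
\end{theorem}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
\item If $\bar\rho$ is not dihedral, none of the forms on $\E$ has complex multiplication.
\item We do not treat supercuspidal representations of depth zero, or those attached to ramified quadratic extensions.
\item Theorem~\ref{T:main}(2) is the analogue of \cite[Corollary 1.3.13]{CM}. We do not prove that $\E$ breaks into finite pieces over the boundary annuli, as the usual eigencurve does \cite{LWX,DY}. Nor do we prove that every component contains a form of weight two.
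\end{enumerate}
\end{remark}

\begin{remark}
We compare with earlier work.
\begin{enumerate}
\item Coleman and Stein \cite{CS} asked which forms of infinite slope are limits of forms of finite slope. Diao and Liu \cite{DL} showed that no such limit is reached along a punctured disk in the eigencurve. The Bernstein eigenvarieties of Breuil and Ding \cite{BD} allow supercuspidal blocks, but within a block the differences of the weights are fixed.
\item Conti \cite{Co} defines a notion of family of infinite slope, and proves that the only supercuspidal families in his sense have complex multiplication. His proof goes through families of potentially trianguline representations. Ours are not of that kind. No $V_x$ is trianguline (Proposition~\ref{P:irred}), so by \cite{BCh}, when $w\notin\Z$, $V_x$ is potentially trianguline only if it is induced.
\item The splitting of $H^1(K,\xi)$ resembles the sign decomposition conjectured by Rubin \cite{Ru} and proved in \cite{BKO,BKNO}. That decomposition relies on symplectic self-duality, which $\Ind\xi$ does not have.
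\item The idea of cutting an eigencurve out of a deformation space by a local condition is Kisin's \cite{Ki03}.
\end{enumerate}
\end{remark}

\subsection{Idea of the proof}
There are three main points.
\begin{enumerate}
\item A $(\varphi,\Gamma)$-module is a $\Gamma$-equivariant bundle on a closed annulus whose two ends are glued by $\varphi$. It is trianguline if it has a $\Gamma$-stable line which is glued to itself. We ask instead for a $\Gamma$-stable line which is glued to a \emph{transverse} line, much as in the definition of a Deligne--Lusztig variety.
\item Such modules exist because, for $\delta\in\W^\circ$, the ends can be placed where $\xi$ has no $\Gamma$-cohomology. Every extension then splits canonically on the ends, and we glue by exchanging the two summands.
\item In place of the compactness of $U_p$, we show that bounded subsets of $\cS$ give representations of bounded ramification modulo $p$. Global deformations with this property stay in an affinoid. This makes $\E$ finite over $\cS$.
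\end{enumerate}

\subsection{Structure of the paper}
Section~\ref{S:coh} splits $H^1(K,\xi)$. Section~\ref{S:mod} constructs the $V_x$. Section~\ref{S:cpt} proves the compactness statement, and Section~\ref{S:curve} constructs $\E$.

\subsection{Notation}
We normalize $v(p)=1$ and $|p|=1/p$. The cyclotomic character corresponds to $\alpha\mapsto\alpha|\alpha|$ and has Sen weight $1$. Points are rigid points unless they are called Berkovich points, and we extend coefficients when convenient. We write $\Gamma=\Z_p^\times$. Its cohomology is computed by $\gamma_0-1$ on the invariants of $\mu_{p-1}$, where $\gamma_0=1+p$. We use the foundations of \cite{KPX} for families of $(\varphi,\Gamma)$-modules.

\section{Cohomology of $\Gamma$ on annuli}\label{S:coh}

We first find annuli on which $\xi$ has no $\Gamma$-cohomology. We then use them to split $H^1(K,\xi)$.

\subsection{Setup}
For an interval $I\subset(0,1)$, let $A_I$ be the annulus $v(X)\in I$. As usual $\varphi(X)=(1+X)^p-1$, $\gamma(X)=(1+X)^\gamma-1$ and $t=\log(1+X)$. The zeros of $t$ lie on the circles $v(X)=1/p^{m-1}(p-1)$, and those on one circle form a single $\Gamma$-orbit. We write the action of the Lie algebra of $\Gamma$ as $\nabla=t(1+X)\partial$, so that $\partial=d/dX$ on functions.

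Let $S\subset\W$ be an affinoid. By \cite{BC}, $D_\delta=\Drig(\Ind\delta)$ is a vector bundle on $S\times A_{(0,r_0]}$ for some $r_0$. It carries an action of $K$, so the two embeddings $K\to E$ give a decomposition
\[
D_\delta=L_1\oplus L_2 .
\]
The group $\Gamma$ preserves the two lines, and $\varphi$ exchanges them. Put $M=\Hom(L_2,L_1)$. Then $\varphi^*M=M^{-1}$ and $M\oplus M^{-1}=\Drig(\Ind\xi)$. The bundle $M$ depends only on $\xi$, multiplicatively. The connection $\partial$ on $M$ has simple poles at the zeros of $t$. Its residue is the Sen weight, which is $w$ and $-w$ on alternate circles.

We write $N(I)$ for the sections of a bundle $N$ over $S\times A_I$. At a point of $S$, we write $N_r$ for the base change of $N$ to the completed field of rational functions for the Gauss norm with $|X|_r=p^{-r}$.

Shrinking $S$ around a given Berkovich point, we may assume that $L_1$ and $L_2$ are free over $I_0=[r_0/p^3,r_0]$. Applying $\varphi$ gives bases over every $I_0/p^i$, and we use these to define norms. Choose $s\ge1$ so that $1+p^s\Z_p$ acts trivially modulo $p$ on these bases. Call a closed interval $[a,b]$ \emph{small} if $b\le p^2a$ and $b\le\min(r_0,p^{-s-1})$. A small interval lies in some $I_0/p^i$. For $r$ in it, and $f\ne0$ in $M^{\pm1}_r$,
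\begin{equation}\label{E:small}
|\gamma f-f|_r\le\max\big(|X|_r^{p^s-1},p^{-1}\big)|f|_r<|X|_r^{p^{s-1}}|f|_r\qquad(\gamma\in1+p^s\Z_p).
\end{equation}

The next lemma is the usual Tate--Sen estimate; compare \cite{CC} and \cite[\S3.1]{KPX}.

\begin{lemma}\label{L:TS}
Let $N=M^{\pm1}$ and let $I$ be small.
\begin{enumerate}
\item The map $\varphi:N(I)\to(\varphi^*N)(I/p)$ induces an isomorphism on $\Gamma$-cohomology.
\item Let $r\in I$ and $f\in(\varphi^{j*}N)_{r/p^j}$. Write $f=\sum_{0\le i<p^j}(1+X)^i\varphi^j(f_i)$ with $f_i\in N_r$. Then $|f|\le\max|f_i|\le p|f|$, and $|f_i|\le p^2\sup_\gamma|\gamma f-f|$ for $i\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $X^i$ with $i<p^j$ form an orthogonal basis over the image of $\varphi^j$, with norms between $p^{-1}$ and $1$. They are related to the $(1+X)^i$ by a unipotent integral matrix. This gives the first inequalities in (2).

For $i\ne0$, take $\gamma=1+p^n$ with $n=\max(s,j-v(i))$. It permutes the summands and preserves the $i$th. On that summand $\gamma-1$ acts by
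\[
f_i\mapsto\big((1+X)^u-1\big)f_i+(1+X)^u(\gamma f_i-f_i),\qquad u=ip^{n-j}.
\]
Here $0\le v(u)\le s-1$. So $(1+X)^u-1$ is a unit of norm at least $|X|^{p^{s-1}}>p^{-1}$, and the first term dominates by \eqref{E:small}. This proves (2). For $j=1$ it shows that $\gamma-1$ is bijective on the cokernel of $\varphi$, which proves (1).
\end{proof}

\begin{definition}
For a basis $e$ of $M^{\pm1}$, put $q_n=X^n\partial^n(e)/n!e$. A \emph{window} for $S$ is a small interval $J=[a,b]$ with $a<b<pa$, such that $t$ has no zero on $A_J$ and the following holds for both $M$ and $M^{-1}$. For some $n\ge1$, the function $q_n$ is a unit on $S\times A_J$, and $|q_i|<|q_n|$ everywhere on it for $0\le i<n$.

The \emph{arc} of $J$ is $I=[a/p,b]$. Its two ends are $J$ and $J/p$.
\end{definition}

\begin{lemma}\label{L:window}
Let $J$ be a window and $N=M^{\pm1}$.
\begin{enumerate}
\item $H^*(\Gamma,N(J'))=0$ for every closed subinterval $J'$ of every $J/p^j$, $j\geq0$.
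\item There is $C\ge1$ such that $|f|\le C\sup_\gamma|\gamma f-f|$ for all points of $S$, all $r\in J$, all $j\ge0$ and all $f\in(\varphi^{j*}N)_{r/p^j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Leibniz rule, $X^n\partial^n/n!$ acts on the coefficient of $e$ as
\[
q_n\Big(1+\sum_{i=1}^n\frac{q_{n-i}}{q_n}\cdot\frac{X^i}{i!}\frac{d^i}{dX^i}\Big).
\]
The sum has norm less than $1$. So $\partial$, and hence $\nabla$, is invertible on $N(J')$ for $J'\subset J$. It is also invertible on each $N_r$, with uniformly bounded inverse. For $\gamma=1+p^s$, the operator $\nabla$ is the product of $\gamma-1$ and a bounded operator commuting with it. So the same holds for $\gamma-1$. This proves the case $j=0$. The general case follows from Lemma~\ref{L:TS}, since the zeroth component of $\gamma f-f$ is $\gamma f_0-f_0$.
\end{proof}

\begin{proposition}\label{P:exist}
Every Berkovich point of $\W^\circ$ has an affinoid neighborhood with a window.
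\end{proposition}

\begin{proof}
Call a character $\xi$ of $K^\times/\Q_p^\times$ \emph{bad} if $|q_n|_r\le1$ for all $n$ and all sufficiently small $r$. This is the Robba condition: the solutions of $(M,\partial)$ converge on the whole generic disk. The bad characters form a group.

Suppose that $\xi$ is not bad. Choose a small interval in whose interior some $|q_n|_r$ exceeds $1$, and take $n$ minimal with this property. On a subinterval, $q_n$ and $t$ have no zeros, $|q_n|>1$, and $|q_i|\le1$ for $i<n$. The same holds for $M^{-1}$, whose series $\sum q_nZ^n$ is the inverse of that for $M$. The strict inequalities persist on a neighborhood of the point, so we have a window. It remains to show that a bad point does not lie in $\W^\circ$.

We use two classical facts about differential modules of rank one.
\begin{itemize}
\item Under the Robba condition on an annulus, the exponent $\res(\partial e/e\cdot dX)$ lies in $\Z_p$ (Robba; see \cite[Chapter 13]{Ke10}).
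\item For a character of finite order, the generic radius of convergence near the boundary is $|X|^{1+\mathrm{Sw}}$. Here $\mathrm{Sw}$ is the Swan conductor of its restriction to $G_{K(\mu_{p^\infty})}$, computed in the field of norms (Crew, Matsuda, Tsuzuki; see \cite[Chapter 19]{Ke10}).
\end{itemize}

Let $\xi$ be bad. The exponents on the two sides of a circle of zeros of $t$ differ by $\pm p^{m-1}(p-1)w$. Hence $w\in\Q_p$, and $\xi$ takes values in $\overline\Q_p$. For $g\in\mathrm{Gal}(\overline\Q_p/K)$, the character $\xi^g$ is bad and has the same $w$. So $\xi^g/\xi$ is bad and of $p$-power order. If it were nontrivial, it would be nontrivial on the norm one units $\exp(p\theta\Z_p)$. It would then be wildly ramified over $K(\mu_{p^\infty})$, which the second fact excludes. Thus $T\in K$. It follows that $|T|\le1/p$, that $w\in\O_K\cap\Q_p=\Z_p$, and that $1+T=\exp(p\theta w)$.
\end{proof}

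\begin{proposition}\label{P:split}
Let $S\subset\W^\circ$ have a window $J$ with arc $I$. Restriction gives an isomorphism
\begin{equation}\label{E:split}
H^1(K,\xi)\cong H^1(\Gamma,M(I))\oplus H^1(\Gamma,M^{-1}(I)).
\end{equation}
Both summands are locally free of rank one and commute with specialization. Up to order, they do not depend on $J$. They glue to two line bundles on $\W^\circ$.
\end{proposition}

\begin{proof}
\textbf{Step I:} the isomorphism. Put $N=M\oplus M^{-1}$. Cover $(0,b]$ by the intervals $I/p^j$, which overlap in the $J/p^j$ for $j\ge1$. The \v Cech complex shows that
\[
\big[N((0,b])\xrightarrow{\varphi-1}N((0,b/p])\big]\longrightarrow\big[N(I)\xrightarrow{\varphi-1}N(J/p)\big]
\]
is a quasi-isomorphism. Replacing $b$ by $b/p$ does not change the $\Gamma$-cohomology of the first complex: the restriction map is homotopic to $\varphi$, and Lemma~\ref{L:TS}(1) applies. In the limit we obtain the Herr complex of $N$, which computes $H^*(K,\xi)$ \cite{KPX,Po}. Since $N(J/p)$ is acyclic, this gives \eqref{E:split}.

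At no point is $\xi$ trivial or cyclotomic. So $H^0$ and $H^2$ vanish, and $H^1(K,\xi)$ is locally free of rank two and commutes with specialization. The remaining claims can be checked at a point.

\textbf{Step II:} a duality. Let $B$ be a small interval whose two ends $J_1,J_2$ are acyclic for $M^{\pm1}$. Write $h(N)=\dim H^1(\Gamma,N(B))$. We claim that $h(M)=h(M^{-1})$ whenever both are finite.

Let $N=M^{\pm1}$ and $N'=tN^{-1}$. The quotient $N^{-1}(B)/N'(B)$ is finite-dimensional, and neither module has invariants. Hence $h(N')=h(N^{-1})$. The pairing $\res(fg\,dt/t)$ between $N$ and $N'$ is $\Gamma$-invariant. Given $f\in N(B)^{\mu_{p-1}}$, solve $(\gamma_0-1)f_i=f$ on $J_i$, and consider the functional
\[
g\longmapsto\res_{J_1}(f_1g\,dt/t)-\res_{J_2}(f_2g\,dt/t)\qquad(g\in N'(B)).
\]
It factors through the $\Gamma$-coinvariants, which have dimension $h(N')$. It vanishes exactly when $f_1$ and $f_2$ have the same Laurent coefficients, that is, when $f$ is a coboundary on $B$. So $h(N)\le h(N^{-1})$, and the claim follows by symmetry. Taking $B=I$, both summands in \eqref{E:split} have rank one.

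\textbf{Step III:} independence. Shrinking a window, or dividing it by $p$, does not change the pair of lines. So we may assume that a second window $J'$ lies strictly between $J/p$ and $J$. Write $I=B\cup B'$ with $B\cap B'=J'$ and $J\subset B$. The arc of $J'$ is $B'\cup B/p$. By Mayer--Vietoris, $H^1(K,\xi)$ is the sum of the four groups $H^1(\Gamma,M^{\pm1}(B))$ and $H^1(\Gamma,M^{\pm1}(B'))$. By Step II, one of $B$ and $B'$ is acyclic. The other one gives the decomposition for both windows.

By Proposition~\ref{P:exist}, the pairs of lines now define a topological double cover of the Berkovich space $\W^\circ$. It is trivial, because connected open subsets of a Berkovich disk are simply connected.
\end{proof}

\section{The local families}\label{S:mod}

In this section we construct the representations $V_x$ and identify them at classical weights.

\subsection{The construction}\label{SS:constr}
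Let $S\subset\tW$ be a connected affinoid with a window $J$ and arc $I$. Number $L_1,L_2$ so that $\ell=H^1(\Gamma,M(I))$, and shrink $S$ so that this module is free. Over $\cS|_S=S\times\A^1$ there is a universal extension of $\Gamma$-equivariant bundles
\begin{equation}\label{E:ext}
0\to L_1(I)\to D(I)\to L_2(I)\to0 ,
\end{equation}
whose class is $y$. By Lemma~\ref{L:window}, it has unique $\Gamma$-equivariant splittings over $J$ and over $J/p$. These identify $D$ with $D_\delta$ on both ends. The Frobenius of $D_\delta$ therefore gives an isomorphism $\varphi^*D(J)\cong D(J/p)$. We use it to glue the bundles $\varphi^{j*}D(I)$ for $j\geq0$. The result is a family $D$ of $(\varphi,\Gamma)$-modules on $S\times\A^1$, with $\det D=\det D_\delta$.

The fiber $D_x$ does not depend on $J$. Indeed, take the notation of Step III above. For either window, $D_x$ is built from the extensions defined by $y$ on the translates of $B$ and $B'$, glued by the unique splittings on the overlaps.

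\begin{proposition}\label{P:irred}
\begin{enumerate}
\item Each $D_x$ is absolutely irreducible. Hence $D_x=\Drig(V_x)$ for an absolutely irreducible $V_x$ with determinant $\psi$.
\item If $D_{\delta,y}\cong D_{\delta,y'}$ with $y,y'\in\ell$, then $y=y'$. The same holds for $y,y'\in\ell\otimes A$, where $A$ is a local Artinian algebra.
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $J$ by $J/p^{2j}$, we may assume that the submodule or isomorphism in question is defined over $I$.

(1) Let $D'$ be a saturated submodule of rank one. By Lemma~\ref{L:window}(2), the only $\Gamma$-stable lines over $J$ are $L_1$ and $L_2$. Frobenius exchanges them. So $D'$ equals $L_1$ on one end of $I$ and $L_2$ on the other. This is impossible, because a line which equals $L_1$ on one end equals $L_1$ on all of $I$. Thus $D_x$ is irreducible. By the slope filtration theorem \cite{Ke08} it is pure, and it is \'etale because its determinant is.

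(2) Over $J$, an isomorphism is diagonal, with $\Gamma$-invariant and hence constant entries $(\alpha,\beta)$. By analytic continuation it preserves $L_1$ over $I$ and acts on it by $\alpha$. Since it commutes with $\varphi$, it acts on $L_1$ over $J/p$ by $\beta$. So $\alpha=\beta$, and the two extension classes agree.
\end{proof}

\begin{proposition}\label{P:dR}
Let $\delta(\alpha)=\chi(\alpha)\alpha^{k_1}(\alpha^c)^{k_2}$, with $\chi$ a wild type and $k_1\ne k_2$. Let $n=\pm w$ be the Sen weight of $M$ on the unique circle of zeros of $t$ in $A_I$. Then $(\delta,\ell)$ is classical if and only if $n>0$. In that case Theorem~\ref{T:local}(3) holds, and $D_{\delta,y}$ is also de Rham for $y\in\ell\otimes A$ with $A$ Artinian.
\end{proposition}

\begin{proof}
Suppose that $n>0$. We may replace $I$ by $I/p^{2j}$ for large $j$. Since $\delta$ is de Rham, the completion of $L_i$ along the zeros of $t$ in $A_I$ is then generated by $t^{w_i}d_i$, where $d_i$ is $\Gamma$-invariant. Here $d_1,d_2$ is a basis of $D_{\mathrm{dR}}(\Ind\delta)$, and $n=w_1-w_2$.

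The map $d_2\mapsto d_1$ is an invariant section of the completion of $M[1/t]$, with a pole of order $n$. It gives a nonzero element of $(M(I)[1/t]/M(I))^\Gamma$. The boundary map from this group to $H^1(\Gamma,M(I))$ is injective, because $M(I)[1/t]\subset M(J)$ has no invariants. So our element maps to a generator of $\ell$, and we use it to identify $y$ with a scalar.

It follows that \eqref{E:ext} splits after inverting $t$. By uniqueness, this splitting extends those on the two ends. Hence
\[
D_{\delta,y}[1/t]=D_\delta[1/t]
\]
as $(\varphi,\Gamma)$-modules, and the completion of $D_{\delta,y}$ is the lattice generated by $t^{w_1}d_1$ and $t^{w_2}(d_2+yd_1)$. By Berger's dictionary \cite{Be}, $D_{\delta,y}$ is de Rham, with the weights and the Weil--Deligne representation of $\Ind\delta$, and with Hodge line $\langle d_2+yd_1\rangle$. The argument is the same with Artinian coefficients.

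Since $\Ind\chi$ is irreducible, the de Rham representations with these invariants correspond bijectively to the lines in $\langle d_1,d_2\rangle$. We obtain all of them except $\langle d_1\rangle$, which corresponds to $\Ind\delta'$.

Finally, the first order deformations of $\Ind\delta$ along $\ell$ are de Rham. So $\ell$ is the one-dimensional space $H^1_g(K,\xi)=H^1_f(K,\xi)$. If $n<0$, the same argument shows that the other line is $H^1_f(K,\xi)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:local}}\label{SS:local}
The $V_x$ are given by Proposition~\ref{P:irred}(1). Part (1) holds by construction, and so does the equality $D_{\delta,0}=D_\delta$. The rest of part (2) is Proposition~\ref{P:irred}(2), and part (3) is Proposition~\ref{P:dR}. \hfill$\Box$

\section{A compactness theorem}\label{S:cpt}

The family $D$ need not come from a family of Galois representations, since the reduction of $V_x$ may vary with $x$. So a sequence of global deformations might tend to the boundary of $\cZ$ while the corresponding points of $\cS$ stay bounded. We show that this does not happen.

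\begin{theorem}\label{T:cpt}
Let $S'\subset\cS$ be an affinoid. The points $z\in\cZ$ such that $\rho_z|_{G_{\Q_p}}\cong V_x$ for some $x\in S'$ lie in an affinoid of $\cZ$.
\end{theorem}

We may assume that $S'$ is the product of a disk and an affinoid $S$ as in Subsection~\ref{SS:constr}. Let $e=(e_1,e_2)$ be a basis of $D(I)$ over $S'$, with $e_1$ a basis of $L_1$. Let $x\in S'$, and let $\Lambda\subset V_x$ be a stable lattice with basis $\lambda$. \emph{All constants below are independent of $x$ and $\Lambda$.}

\subsection{The norm defined by a lattice}
Let $F=\F_p((\bX))$, with $v(\bX)=1$, and let $C^\flat$ be its completed algebraic closure. For a perfectoid $C^\flat$-algebra $P$, let $\tB_I(P)$ be the extended Robba ring of \cite{KL15}, with Gauss norms
\[
\Big|\sum p^i[b_i]\Big|_r=\max p^{-i-rv(b_i)} .
\]
For small $I$, the map $X\mapsto[1+\bX]-1$ embeds $\O(A_I)$ isometrically in $\tB_I=\tB_I(C^\flat)$.

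We have $D_x(I)\otimes\tB_I=V_x\otimes\tB_I$. This holds for $I/p^j$ with $j$ large, and then for $I$ because $\varphi$ is bijective on the extended rings. Write $e=\lambda U$. Give $V_x\otimes\tB_I$ the tensor product norms $|\cdot|_r$ for which $\lambda$ is orthonormal. Then $|\varphi f|_{r/p}=|f|_r$, and $\log|f|_r$ is convex in $r$.

There is a second description of these norms. Fix a basis of the overconvergent module $D^\dagger(\Lambda)$ \cite{CC}, and for small $r$ let $\|\cdot\|_r$ be the norm for which it is orthonormal. The matrices of $\Gamma$ in this basis, the matrix relating it to $\lambda$, and their inverses are integral and overconvergent. So their norms tend to $1$ as $r\to0$. Hence $|f|_r=\lim_j\|\varphi^jf\|_{r/p^j}$, and $\Gamma$ acts with norm at most $2$ for $\|\cdot\|_r$ once $r$ is small enough.

\begin{lemma}\label{L:dist}
After scaling the isomorphism $D_x\cong\Drig(V_x)$, the norms $|U|_r$ and $|U^{-1}|_r$ for $r\in I$ are bounded by a constant.
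\end{lemma}

\begin{proof}
The determinant of $D$ is the constant family $\Drig(\psi)$. So we can scale so that $\det U$ and its inverse are bounded. It then suffices to bound $|e_1|_r$ and $|e_2|_r$. Let $e_2'$ and $e_2''$ be the projections of $e_2$ to $L_2$ given by the splittings over $J$ and $J/p$. They differ from $e_2$ by bounded multiples of $e_1$. Put $h(r)=\log|e_1|_r$.

\textbf{Step I:} we show that
\begin{equation}\label{E:orth}
\log|e_2'|_r=-h(r)+O(1)\qquad(r\in J).
\end{equation}
Apply $\varphi^j$ with $j$ large, and work with the norm $\|\cdot\|_{r/p^j}$. We omit $\varphi^j$ from the notation. Let $u=fe_1+e_2'$, and view $f$ as an element of $M$. The element $\gamma\in\Gamma$ multiplies $e_2'$ by a function $c_\gamma$ of norm one, and
\[
\gamma u-c_\gamma u=c_\gamma(\gamma f-f)e_1 .
\]
So $|\gamma f-f|\,\|e_1\|\le2\|u\|$. By Lemma~\ref{L:window}(2), $|f|\,\|e_1\|\le2C\|u\|$, and therefore $\|e_2'\|\le2C\|u\|$. The infimum of $\|u\|$ over all $f$ is $\|e_1\wedge e_2'\|/\|e_1\|$, and it is at most $\|e_2'\|$. Letting $j\to\infty$ gives \eqref{E:orth}.

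Up to bounded units, $\varphi$ sends $e_1$ to $e_2''$ and $e_2'$ to $e_1$. Hence
\begin{equation}\label{E:frob}
h(r/p)=-h(r)+O(1),\qquad\log|e_2''|_{r/p}=h(r)+O(1)\qquad(r\in J).
\end{equation}

\textbf{Step II:} we show that $h=O(1)$ on $J=[a,b]$. Let $m$ be the midpoint of $J$. At the radii $m$ and $m/p$, both $\log|e_1|$ and $\log|e_2|$ are at most $|h(m)|+O(1)$. By convexity this holds on all of $[m/p,m]$. Using \eqref{E:orth} on $[a,m]$ and \eqref{E:frob} on $[m,b]$, we get
\[
|h(r)|\le|h(m)|+O(1)\qquad(r\in J).
\]
By \eqref{E:orth}, the convex function $h$ is also concave up to $O(1)$. So it is affine on $J$ up to $O(1)$, and the last inequality bounds its slope. Thus $h=h(m)+O(1)$ on $J$, and $h=-h(m)+O(1)$ on $J/p$.

By convexity, the slope of the chord of $h$ over $[b/p,a]$ lies between the slopes of the chords over $J/p$ and over $J$. Both of these are bounded. Hence $h(m)=O(1)$. So $e_1$ and $e_2$ are bounded on both ends of $I$, and therefore on $I$.
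\end{proof}

\begin{definition}
For a finite $\F_p[G_{\Q_p}]$-module $V$, let $D(V)$ be its $(\varphi,\Gamma)$-module over $F$. Let $\cC_N$ be the class of those $V$ for which $D(V)$ has a $(\varphi,\Gamma)$-stable $\F_p\llbracket\bX\rrbracket$-lattice $\fM$ such that
\begin{equation}\label{E:height}
\bX^N\fM\subset\varphi^*\fM,\qquad(\gamma-1)\fM\subset\bX\fM\quad\text{for }\gamma\in1+p^N\Z_p .
\end{equation}
This class is closed under direct sums, subobjects and quotients: take sums, intersections and images of lattices.
\end{definition}

\begin{proposition}\label{P:ram}
There is a constant $N$ such that $\Lambda/p\in\cC_N$.
\end{proposition}

\begin{proof}
We bound the ramification by moving the embedding of $F$ in a small disk, following the idea of Fontaine and of Abbes--Saito \cite{AS}. Let $m$ be the midpoint of $J$. Write $\varphi(e)=eA$ at radius $m/p$, so that $\varphi(U)=UA$. Write $\gamma(e)=eG_\gamma$.

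\textbf{Step I:} $\Lambda/p$ is constant on a disk. Let $P=C^\flat\langle u^{1/p^\infty}\rangle$, and define $\iota:F\to P$ by $\bX\mapsto\bX+\bX^nu$. It induces $\varphi$-equivariant maps $\O(A_I)\to\tB_I(P)$. On the pullback $\iota^*D_x$, Frobenius acts on the basis $f=\iota^*(e)U^{-1}$ by the matrix
\[
B=U\,\iota(A)A^{-1}\,U^{-1}.
\]
As $n\to\infty$, the matrix $\iota(A)$ tends to $A$, uniformly on $S'$. By Lemma~\ref{L:dist}, we can fix a constant $n$ such that $|B-1|_{m/p}\le\epsilon:=p^{-3}$. Also $B=1$ at $u=0$.

We now use the approximation argument of \cite[\S7.1]{KL15}. Write $B=1+B^++B^-$, where $B^+$ is a sum of terms $p^i[b]$ with $i\ge1$, and $B^-$ is a sum of such terms with $i\le0$. We can arrange that both vanish at $u=0$ and have norm at most $\epsilon$. The matrix $B^-$ converges on $[m/p,m]$, and
\[
|\varphi(B^-)|_{m/p}=|B^-|_m\le|B^-|_{m/p}^p .
\]
So replacing $f$ by $f(1+B^-)$ turns $B$ into $1+B^+$ plus an error of norm at most $\epsilon|B^-|_{m/p}$. Split the error in the same way and repeat. In the limit we get a matrix $W$, with $|W-1|\le\epsilon$ and $W=1$ at $u=0$, such that Frobenius acts on $fW$ by an integral overconvergent matrix congruent to $1$ modulo $p$.

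\'Etale models of a $\varphi$-module correspond to lattices in its local system \cite[\S8.5]{KL15}. So $fW$ defines a lattice in $\iota^*V_x$. It agrees with $\iota^*\Lambda$ at $u=0$, and hence everywhere, since the disk is connected. The reduction of $fW$ modulo $p$ is therefore a $\varphi$-fixed basis of $\iota^*D(\Lambda/p)$, equal to $\lambda$ at $u=0$.

Let $L/F$ be the Galois extension cut out by $\Lambda/p$. We have shown that $\iota$ extends to a map $\iota_L:L\to P$ which is the inclusion at $u=0$. As $L/F$ is separable, $\iota_L$ lands in $C^\flat\langle u\rangle$.

\textbf{Step II:} the height. Let $\pi$ be a uniformizer of $L$, and put $\pi(u)=\iota_L(\pi)\in\O_{C^\flat}\langle u\rangle$. Write $\bX$ as a power series in $\pi$, apply $\iota_L$ and differentiate at $u=0$. This gives $(d\bX/d\pi)\,\pi'(0)=\bX^n$. So the different of $L/F$ divides $\bX^n$.

Put $\fM=(\Lambda/p\otimes_{\F_p}\O_L)^{\mathrm{Gal}(L/F)}$. Let $(b_i)$ be a basis of $\O_L$ over $\O_F$, with dual basis $(b_i^*)$. Every $\mu\in\Lambda/p\otimes\O_L$ equals $\sum b_i^*\operatorname{Tr}(b_i\mu)$, so $\bX^n\mu\in\O_L\fM$. Applying $\varphi$ gives $\bX^{pn}\fM\subset\O_L\varphi(\fM)$. By faithful flatness, $\bX^{pn}\fM\subset\varphi^*\fM$.

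\textbf{Step III:} the action of $\Gamma$. By Lemma~\ref{L:dist}, we can fix a constant $N\ge pn$ such that $|UG_\gamma U^{-1}-1|\le\epsilon$ for $\gamma\in1+p^N\Z_p$. For such $\gamma$ put $u_\gamma=(\gamma\bX-\bX)/\bX^n$. Then $v(u_\gamma)\ge1$.

At $u=u_\gamma$ the map $\iota$ becomes $\gamma$. So $\iota_L$ becomes the restriction of some $g\in G_{\Q_p}$ lifting $\gamma$. Since $g\pi=\pi(u_\gamma)$, the element $g$ acts trivially on $\O_L/\bX$.

Identify $\gamma^*D_x$ with $D_x$. Then the basis $fW$ specializes to $\lambda\Omega$, where $\Omega=UG_\gamma U^{-1}W(u_\gamma)$ is integral and $|\Omega-1|_{m/p}\le\epsilon$. On the other hand, the reduction of $fW$ is $(1\otimes\iota_L)(\lambda)$, which specializes to $g\lambda$. So $\Omega$ modulo $p$ is the matrix of $g$. In a $\Z_p$-basis of $\Lambda$, the entries of $\Omega-1$ modulo $p$ therefore lie in $\F_p$ and have positive valuation. They must vanish. Thus $g$ acts trivially on $\Lambda/p$, and $(\gamma-1)\fM\subset\bX\fM$.
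\end{proof}

Let $R_N$ be the largest quotient of $R/p$ such that, over each of its finite quotients, the universal representation restricted to $G_{\Q_p}$ lies in $\cC_N$. It exists by the closure properties of $\cC_N$.

\begin{proposition}\label{P:finite}
The ring $R_N$ is finite.
\end{proposition}

\begin{proof}
If not, there is a nonconstant local homomorphism $R_N\to k\llbracket Y\rrbracket$ with $k$ finite. Let $V$ be the resulting representation, and put $D_V=\varprojlim D(V/Y^j)$. Each $V/Y^j$ lies in $\cC_N$.

\textbf{Step I:} algebraization. The lattices in $D(V/Y^j)$ satisfying \eqref{E:height} are finite in number, since they have bounded height. The largest of them is stable under $k\llbracket Y\rrbracket$. So we can choose such lattices $\fM_j$, stable under $k\llbracket Y\rrbracket$, with $\fM_{j+1}\to\fM_j$ surjective. The kernels of these maps form an increasing sequence of lattices of bounded height in $D(V/Y)$, which must stabilize. Hence $\fM=\varprojlim\fM_j$ is a finite torsion-free $k\llbracket Y,\bX\rrbracket$-module, and the $Y$-adic completion of $\fM[1/\bX]$ is $D_V$.

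Replace $\fM$ by its reflexive hull, which is free and does not change $\fM[1/\bX]$. The group $1+p^N\Z_p$ still acts trivially on $\fM/\bX$, because it does so on a submodule of full rank. So the action of $\Gamma$ is continuous even for the discrete topology on $k\llbracket Y\rrbracket$ \cite[Appendix D]{EG}. Thus $\fM[1/\bX]$ defines a morphism from the scheme $\operatorname{Spec}k\llbracket Y\rrbracket$ to the Emerton--Gee stack $\mathcal X$ of rank two \'etale $(\varphi,\Gamma)$-modules.

\textbf{Step II:} reduction to weight two. We use the following results of \cite{EG}. The reduced substack $\mathcal X_{\mathrm{red}}$ is of finite type over $\F_p$. For each inertial type $\tau$ there is a closed substack $\mathcal X^\tau$ whose versal rings are the potentially semistable deformation rings of type $\tau$ and Hodge--Tate weights $0,1$ \cite[\S4.8]{EG}.

Every two-dimensional mod $p$ representation of $G_{\Q_p}$ has a lift of this kind with $\tau$ tame. So finitely many $\mathcal X^\tau$ cover $\mathcal X_{\mathrm{red}}$. As $k\llbracket Y\rrbracket$ is a domain, our morphism factors through one of them. Hence $V|_{G_{\Q_p}}$ is a point of a potentially semistable deformation ring of weight two.

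Let $\psi'$ be the lift of $\det\bar\rho$ which is the cyclotomic character times a Teichm\"uller lift. Since $\det V$ is constant and $p$ is odd, we may take this ring to have determinant $\psi'$. At the primes different from $p$, the framed deformation rings with fixed determinant are flat over $\O$ \cite{Sh}, so $V$ factors through the closure of a component of the generic fiber. The global deformation ring with these local conditions is finite over $\O$, by \cite[Theorem 6.1.1]{Sn}; see also \cite[Proposition 4.1.2]{EGPZ}. (The extra hypothesis made there for $p=5$ always holds over $\Q$.) So $V$ is constant, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T:cpt}}
Take $N$ as in Proposition~\ref{P:ram}. Let $\mathfrak m$ be the maximal ideal of $R$. By Proposition~\ref{P:finite}, $\mathfrak m^dR_N=0$ for some $d$. Let $z$ be as in the theorem, with ring of integers $\O_z$. The representation over the image of $R\to\O_z/p$ embeds in $\Lambda/p$, for the natural lattice $\Lambda$ in $\rho_z$. So this map factors through $R_N$. Hence $|f(z)|\le p^{-1/d}$ for all $f\in\mathfrak m$, and these inequalities define an affinoid. \hfill$\Box$

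\section{The supercuspidal eigencurve}\label{S:curve}

We can now define the curve, as the set
\[
\E=\big\{(x,z)\in\cS\times\cZ\ \big|\ \rho_z|_{G_{\Q_p}}\cong V_x\big\}.
\]
The map $\wt$ is the projection to $\tW$.

\begin{proposition}\label{P:closed}
The set $\E$ is a closed analytic subset of $\cS\times\cZ$. With its reduced structure, it is finite over $\cS$.
\end{proposition}

\begin{proof}
Since $V_x$ is irreducible, $\E$ is the locus where $H^0(D_x^\vee\otimes\Drig(\rho_z))\ne0$. By \cite[\S4.4]{KPX}, the cohomology of a family of $(\varphi,\Gamma)$-modules is computed by a perfect complex in degrees $[0,2]$, compatibly with base change. So this locus is closed.

Embed $\cZ$ in an open polydisk. By Theorem~\ref{T:cpt}, the part of $\E$ over an affinoid $S'$ is closed in the product of $S'$ and a closed polydisk, and lies inside a strictly smaller polydisk. It is therefore affinoid and proper over $S'$, hence finite.
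\end{proof}

\begin{lemma}\label{L:weights}
Let $\chi$ be a wild type. Every connected component of $\tW$ has an affinoid containing infinitely many classical weights of type $\chi$. Each classical weight is a limit of other classical weights of the same type.
\end{lemma}

\begin{proof}
Replacing $(k_1,k_2)$ by $(k_1+1,k_2-1)$ permutes the $p+1$ disks of $\W$ transitively. So the given disk contains a character $\delta_0(\alpha)=\chi(\alpha)\alpha^{k_1}(\alpha^c)^{k_2}$. For $j\in\Z_p$ put
\[
\delta_j(\alpha)=\delta_0(\alpha)(\alpha/\alpha^c)^{(p+1)j}.
\]
All the $\delta_j$ lie in $\W^\circ$, because $\chi(\exp(p\theta))$ is a nontrivial root of unity. Moreover $w(\delta_j)=w(\delta_0)+2(p+1)j$ vanishes at some $j_0\in\Z_p$.

On the given component, choose a connected neighborhood of $\delta_{j_0}$ with a window. There, the Sen weight $n$ of Proposition~\ref{P:dR} equals $\pm w$ for a fixed sign. Infinitely many integers $j$ near $j_0$ make it positive, and these give classical weights. The second claim follows in the same way, using a window around the given classical weight.
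\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
\textbf{Step I:} a lower bound for the dimension. Let $(x,z)\in\E$. By \cite[Theorem 0.2]{KL10}, a family of $(\varphi,\Gamma)$-modules which is \'etale at a rigid point comes from a family of Galois representations near that point. So near $(x,z)$, the set $\E$ is cut out by the equality of two families of traces. Its completed local ring is the reduced quotient of
\[
Q=\widehat\O_{\cS,x}\,\widehat\otimes_{R_x}\,\widehat\O_{\cZ,z},
\]
where $R_x$ is the deformation ring of $V_x$ with determinant $\psi$.

As $V_x$ is absolutely irreducible, $H^2(\Q_p,\ad^0V_x)=0$, and $R_x$ is a power series ring in three variables. The space $\cS$ is smooth of dimension two. As $\bar\rho$ is odd, the global Euler characteristic formula shows that every component of $\cZ$ has dimension at least two. Hence $\dim Q\ge2+2-3=1$.

\textbf{Step II:} classical points. By Theorem~\ref{T:local}(3), a point over a classical weight of type $\chi$ maps to a point of type $\chi$. Conversely, a point of type $\chi$ occurs over the classical weight above $\delta$, or else over the one above $\delta'$ with $y=0$.

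Now let $(x,z)$ be classical, and take a tangent vector $(y',z')$ of $Q$ which is zero on $\tW$. By Proposition~\ref{P:dR}, the deformation $z'$ is de Rham at $p$. The local components of a newform are generic, so $z'$ lies in the Bloch--Kato Selmer group $H^1_f(\Q,\ad^0\rho_z)$. This group vanishes by \cite[Theorem 5.4]{NT}, which applies to every newform of weight at least two without complex multiplication by a subfield of $\Q(\mu_{p^\infty})$. Our hypothesis on $\bar\rho$ excludes that case. So $z'=0$, and then $y'=0$ by Proposition~\ref{P:irred}(2).

Thus $Q$ is a quotient of the completed local ring of $\tW$. By Step I the two rings are equal, so $\wt$ is \'etale at $(x,z)$. This proves (1).

A component of $\E$ of dimension greater than one would surject onto a connected component of $\cS$, by Proposition~\ref{P:closed}. By Lemma~\ref{L:weights}, it would have a one-dimensional fiber over a classical weight, contradicting (1). So $\E$ is equidimensional of dimension one.

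\textbf{Step III:} the image of a component. Let $C$ be an irreducible component. By Proposition~\ref{P:closed}, its image $C'$ in $\cS$ is an irreducible closed curve.

Suppose that $C'$ is a fiber $\A^1$ of $\cS\to\tW$. Bounded functions on an irreducible finite cover of $\A^1$ are constant. So $z$ is constant on $C$, which contradicts Theorem~\ref{T:local}(2). Hence $C'$ contains no fiber.

Let $S\subset\tW$ be a connected affinoid over which $\ell$ is trivial. After a finite extension of $E$, we may take $S$ to be a closed disk with finitely many open disks removed. Line bundles on the product of $S$ with a closed disk are then trivial \cite{vdP}. Letting the radius of the disk grow, we see that $C'\cap(S\times\A^1)$ is the zero locus of an entire series $\sum a_iy^i$ with $a_i\in\O(S)$.

A nonconstant entire function has a zero. So the points of $S$ not in $\wt(C)$ are exactly the common zeros of $a_1,a_2,\dots$. The complement of $\wt(C)$ is thus an analytic subset of $\tW$. In the connected component containing $\wt(C)$ it is a proper subset, hence discrete. This proves (2). \hfill$\Box$

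\subsection{Proof of Corollary~\ref{C:types}}
By Theorem~\ref{T:main}(2), $C$ misses only finitely many points of the affinoid in Lemma~\ref{L:weights}. So it contains classical points of type $\chi$ of infinitely many weights. The map $\wt$ is \'etale at each of them. By the second part of Lemma~\ref{L:weights}, each is therefore a limit of other classical points of type $\chi$ on $C$. A subset of an irreducible curve with an accumulation point is Zariski dense. \hfill$\Box$

\end{document}
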